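# Noetherian polynomial functors in positive characteristic: a classification, and counterexamples for twisted commutative algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let k be a field of characteristic p > 0 and F a strict polynomial functor of finite length. We prove that Sym(F) is GL-noetherian if and only if F is a sum of constant functors and Frobenius twists of the identity. We also show that the twisted commutative algebras Sym(Sym²) and Sym(Λ²), and the group algebra of the finitary symmetric group, fail the ascending chain condition on ideals for every p. The ideals come from quantum SL₄ at a root of unity of p-power order.

## 1. Introduction

Write V for the identity functor and V^{(a)}, a ≥ 0, for its Frobenius twists. A *GL-ideal* of Sym(F) is an ideal that is a strict polynomial subfunctor. For infinite k, this is a GL_∞-stable ideal of Sym(F(k^∞)). The algebra is *GL-noetherian* if its GL-ideals satisfy the ascending chain condition (ACC).

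The multilinear weight spaces of Sym(F), of weights (1ⁿ), together with their S_n-actions form a *twisted commutative algebra* (tca). Ideals of a tca are graded and S_n-stable. Let A⁺ and A⁻ be the tca's obtained from Sym(Sym²V) and Sym(Λ²V). Each has one generator, in degree two. The space A⁺_n has the perfect matchings of {1,…,n} as a basis, and A⁺-modules are also called FIM-modules.

### Previously known results

- Draisma [Dr] proved ACC for radical GL-ideals.
- Cohen's theorem [C, HS] gives GL-noetherianity when F is a finite sum of constants and twists V^{(a)}.
- Over ℂ, Nagpal, Sam and Snowden [NSS] proved that A⁺ and A⁻ are noetherian.
- The known counterexamples are Ganapathy's (see [G3] for a recent account). They are Sym(Λ²V) for p = 2 [G1] and, for each p, an algebra of polarizations with generators in degrees 1,…,p [G2]. Both rely on Frobenius twists, which have no multilinear part.
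- The concluding remarks of [G2] leave two problems open. Are GL-algebras generated in degrees less than p noetherian? Are finitely generated tca's noetherian?
- For S_∞ = ⋃S_n, two-sided ideals of kS_∞ satisfy ACC in characteristic zero [FL]. In characteristic p the maximal ideals are known [BaK, M].

### New results

Call a family of ideals (I_S), indexed by the subsets S of ℤ_{>0}, *strict* if S ⊊ S′ implies I_S ⊊ I_{S′}. A strict family contains an infinite ascending chain, and even a chain isomorphic to (ℝ,<). Throughout, k is any field of characteristic p > 0.

**Theorem A.** *Let F be a strict polynomial functor of finite length. Then Sym(F) is GL-noetherian if and only if F is a direct sum of constant functors and functors V^{(a)}. In every other case Sym(F) has a strict family of GL-ideals.*

**Theorem B.** *The tca's A⁺ and A⁻ have strict families of ideals. In particular, finitely generated tca's need not be noetherian, in any positive characteristic.*

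**Theorem C.** *The algebra kS_∞ has a strict family of two-sided ideals.*

Theorem A replaces the individual examples of [G1, G2] by a complete classification. It also answers the first problem negatively for every odd p; for p = 2 that problem is covered by Cohen's theorem. Theorem B answers the second problem in every positive characteristic. To my knowledge all three theorems are new. Characteristic zero is not addressed.

### Method

We find infinitely many independent invariants in tilting modules for quantum SL₄ (§§2–3) and reduce them modulo p (§§4–5). A local geometric argument then passes from degree two to all F (§6).

The description of tensor ideals by subfunctors of Hom(**1**,−) is taken from Coulembier [Co]. Coulembier, Etingof and Ostrik [CEO] study these ideals for quantum groups and find a complicated lattice already in type B₂. The computation in §2 was suggested by Lusztig's example of a W-graph that is not locally finite [L].

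## 2. A Kazhdan–Lusztig computation

We use the antispherical module 𝒩 of affine type A₃, in Soergel's normalization [S].

Let 𝒳 be the set of strictly decreasing a ∈ ℤ⁴ with sum 6 and with entries pairwise incongruent modulo 4. The points a/4 represent the dominant alcoves, and ρ = (3,2,1,0) gives the fundamental alcove.

For i ∈ ℤ/4, obtain as_i from a by adding 1 to the entry congruent to i−1 and subtracting 1 from the entry congruent to i. This step goes *up* if the raised entry is to the left of the lowered one, and *down* otherwise.

The module 𝒩 has ℤ[v^{±1}]-basis N_a, a ∈ 𝒳. The Kazhdan–Lusztig generators act by

$$N_aC_i=\begin{cases}N_{as_i}+vN_a&\text{if the step goes up},\\ N_{as_i}+v^{-1}N_a&\text{if it goes down and }as_i\in\mathcal X,\\ 0&\text{if }as_i\notin\mathcal X.\end{cases}$$

They satisfy C_iC_jC_i − C_i = C_jC_iC_j − C_j for j = i±1.

The bar involution inverts v, fixes N_ρ and commutes with the C_i. A bar-invariant element of Σ vℤ[v]N_a is zero. For each b there is a unique bar-invariant element

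$$\underline N_b=\sum_a n_{a,b}N_a\in N_b+\sum_a v\mathbb Z[v]N_a.$$

If the step from a to as_i ∈ 𝒳 goes down, put [a]_i = N_a + vN_{as_i}. Then [a]_iC_i = (v+v⁻¹)[a]_i.

We identify quadruples that differ by a multiple of (1,1,1,1). When computing with quadruples of a fixed sum 6+4c, we relabel C_{i−c} as C_i. The rules above then hold verbatim.

Put x_n = ρs_0s_1⋯s_{n−1}. Explicitly,

$$x_{3j}=(4j+3,2,1,0),\quad x_{3j+1}=(4j+4,2,1,-1),\quad x_{3j+2}=(4j+5,2,0,-1).$$

**Proposition 2.1.** *If n ≥ 9 and n ≡ 1 (mod 4), then n_{ρ,x_n} = v³.*

*Proof.* Applying C_0, C_1, C_2, C_3, C_0, C_1 successively to N_ρ gives

$$\begin{aligned}
\underline N_{x_1}&=[4,2,1,-1]_0,&\underline N_{x_4}&=[7,1,0,-2]_3+v[5,3,0,-2]_3,\\
\underline N_{x_2}&=[5,2,0,-1]_1,&\underline N_{x_5}&=[8,1,-1,-2]_0+v[5,4,-1,-2]_0,\\
\underline N_{x_3}&=[6,1,0,-1]_2,&\underline N_{x_6}&=[9,0,-1,-2]_1+v[5,3,0,-2]_1.
\end{aligned}$$

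In particular n_{ρ,x_5} = 0.

Fix t ∈ 4ℤ with t ≥ 0, and write ⟨a,b,c,d⟩_i for [t+a,b,c,d]_i. The rules give the following two tables.

| X | XC₁ | XC₁C₂ |
|---|---|---|
| X₁ = ⟨12,−1,−2,−3⟩₀ | ⟨13,−1,−2,−4⟩₁ + v⟨11,1,−2,−4⟩₁ | ⟨14,−1,−3,−4⟩₂ + v⟨11,2,−3,−4⟩₂ |
| X₂ = ⟨8,1,−1,−2⟩₀ | ⟨9,0,−1,−2⟩₁ | ⟨10,0,−1,−3⟩₂ + v⟨8,2,−1,−3⟩₂ |
| X₃ = ⟨8,2,−1,−3⟩₀ | ⟨9,2,−1,−4⟩₁ + v⟨7,2,1,−4⟩₁ | ⟨10,1,−1,−4⟩₂ + ⟨8,2,−1,−3⟩₂ + v⟨7,2,0,−3⟩₂ |
| X₄ = ⟨4,2,1,−1⟩₀ | ⟨5,2,0,−1⟩₁ | ⟨6,1,0,−1⟩₂ |

| Y | YC₂ |
|---|---|
| Y₁ = ⟨15,−2,−3,−4⟩₃ | ⟨14,−1,−3,−4⟩₂ |
| Y₂ = ⟨11,0,−2,−3⟩₃ | ⟨10,0,−1,−3⟩₂ |
| Y₃ = ⟨11,1,−2,−4⟩₃ | ⟨11,2,−3,−4⟩₂ + ⟨10,1,−1,−4⟩₂ |
| Y₄ = ⟨7,1,0,−2⟩₃ | ⟨7,2,0,−3⟩₂ + ⟨6,1,0,−1⟩₂ |

The tables also hold for t = −4, provided we replace the row of X₄ by zero and delete ⟨6,1,0,−1⟩₂ from Y₄C₂.

Put P_t = X₁ − X₂ + vX₃ + v²X₄. Adding (1,1,1,1) to the quadruples shows that P_{t+4} = Y₁ − Y₂ + vY₃ + v²Y₄. In the labelling of the tables we therefore have

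$$P_tC_1C_2=P_{t+4}C_2,\qquad P_{t+4}C_3=(v+v^{-1})P_{t+4}.$$

We claim that every P_t is bar-invariant. First, $P_{-4}=\underline N_{x_6}-\underline N_{x_2}$. Suppose P_t is bar-invariant and put $Z=P_{t+4}-\overline{P_{t+4}}$. Then ZC₂ = 0 and ZC₃ = (v+v⁻¹)Z. Applying C₃C₂C₃ − C₃ = C₂C₃C₂ − C₂ to Z gives (v+v⁻¹)Z = 0. So Z = 0, and the claim follows by induction.

Now let t = 4j ≥ 0. The elements P_t, P_tC₁ and P_tC₁C₂ are bar-invariant and have coefficients in ℤ[v]. Modulo v they equal N_{x_n} − N_{x_{n−4}}, for n = 3j+9, 3j+10 and 3j+11 respectively. Hence they equal $\underline N_{x_n}-\underline N_{x_{n-4}}$.

The vector N_ρ occurs in these expressions only in v²X₄ for t = 0, where its coefficient is v³. So n_{ρ,x_n} − n_{ρ,x_{n−4}} equals v³ for n = 9 and 0 for n > 9. ∎

## 3. Independent invariants of quantum SL₄

Consider Lusztig's divided power form of U_q(𝔰𝔩₄) over ℤ[q^{±1}], with fundamental modules E, W = Λ²E and E*. A *word* is a tensor product of copies of these modules. For a word X and a ℤ[q^{±1}]-algebra R, put M_R(X) = Hom(**1**,X_R). Write Δ(λ) for Weyl modules and T(λ) for indecomposable tilting modules.

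We use three published results. In the last two, ζ is a root of unity such that ζ² has order ℓ ≥ 7, and we work over K = ℚ(ζ) with q = ζ.

**(F1)** [Do, AST] Over any field, words are tilting modules. The dimension of Hom(X,Y) for words X, Y is determined by their characters, so it is independent of the field and of q. At q = 1 these are homomorphisms for the group scheme SL₄.

It follows that, over a principal ideal domain, Hom(X,Y) commutes with specialization to fields. Indeed, it is a saturated submodule of the module of all linear maps, and it has the right rank.

**(F2)** [DPS, Do] The Hecke algebra H_n surjects onto End(E^{⊗n}). For a partition λ of n with at most four rows, Hom(Δ(λ),E^{⊗n}) is the Specht module S^λ. If e_λ is a primitive idempotent belonging to the simple module D^λ, then e_λE^{⊗n} ≅ T(λ).

**(F3)** [BK, BKW, HM] The algebra H_n has a ℤ-grading. The Specht modules and the projective covers P^μ = H_ne_μ have graded lifts with graded dimensions

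$$\dim_v\operatorname{Hom}(P^\mu,S^\lambda)=d_{\lambda\mu}(v),\qquad \dim_v\operatorname{Hom}(P^\nu,P^\mu)=\sum_\lambda d_{\lambda\nu}(v)d_{\lambda\mu}(v).$$

Here the d_{λμ} are the Lascoux–Leclerc–Thibon polynomials. They satisfy d_{μμ} = 1 and d_{λμ} ∈ vℕ[v] for λ ≠ μ. (We label simple modules by ℓ-regular partitions. The cited papers use the conjugate labelling.)

Suppose λ and μ have at most four rows, and λ+ρ and μ+ρ lie in one regular orbit of the affine Weyl group at level ℓ. Then d_{λμ} = n_{a,b}, where a and b label the alcoves containing (λ+ρ)/ℓ and (μ+ρ)/ℓ. This is a theorem of Goodman–Wenzl [GW] and Varagnolo–Vasserot.

For m ≥ 1 put

$$d_m=m\ell-1,\qquad T_m=T(4d_m\omega_1),\qquad T_{-m}=T(4d_m\omega_3).$$

The diagram automorphism exchanges T_m and T_{−m}.

**Proposition 3.1.** *For each m ≠ 0, the space Hom(**1**,T_m) is one-dimensional, say spanned by f_m. If m ≠ m′, then g∘f_m = 0 for every homomorphism g: T_m → T_{m′}.*

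*Proof.* Let m ≥ 1. The quadruples

$$(4d_m,0,0,0)+\rho=(4m\ell-1,2,1,0),\qquad (d_m^4)+\rho=(m\ell+2,m\ell+1,m\ell,m\ell-1)$$

have the same sum and the same four distinct residues modulo ℓ. So they lie in one regular orbit. Their alcoves are labelled by (16m−1,2,1,0) = x_{12m−3} and by ρ. By Proposition 2.1, the corresponding polynomial is v³. By diagram symmetry the same holds for the highest weight of T_{−m}.

Given m ≠ m′, choose d so large that the highest weights of T_m and T_{m′} are represented by partitions μ ≠ ν of 4d. Put λ = (d⁴), so that Δ(λ) = **1**. Then d_{λμ} = d_{λν} = v³. By (F2) and (F3), the space

$$\operatorname{Hom}(\mathbf 1,T_m)=e_\mu S^\lambda=\operatorname{Hom}(P^\mu,S^\lambda)$$

is one-dimensional and lies in degree 3. The same is true for ν.

Since μ ≠ ν, the space Hom(P^ν,P^μ) lies in strictly positive degrees. Hence every composite P^ν → P^μ → S^λ vanishes. That is, e_νH_{4d}e_μS^λ = 0. By (F2), every map T_m → T_{m′} comes from e_νH_{4d}e_μ. ∎

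For S ⊂ ℤ_{>0} and a word X, define

$$J_S(X)=\sum_{|m|\in S}\operatorname{Hom}(T_m,X_K)\circ f_m\ \subset\ M_K(X).$$

Every homomorphism X_K → Y_K sends J_S(X) into J_S(Y). By Proposition 3.1:

$$\text{if }|m|\notin S,\text{ every homomorphism }X_K\to T_m\text{ kills }J_S(X).\tag{1}$$

From now on, ζ has order a large power of p. The ring 𝒪 = ℤ[ζ]_{(1−ζ)} is a discrete valuation ring with fraction field K, uniformizer π = 1−ζ and residue field 𝔽_p. The parameter q = ζ reduces to 1. Strict families survive field extension, so it suffices to prove Theorems B and C over 𝔽_p.

## 4. Proof of Theorem C

Let J̄_S(X) be the image of J_S(X) ∩ M_𝒪(X) in M_{𝔽_p}(X). The intersection is a saturated sublattice, so dim J̄_S(X) = dim J_S(X). By (F1), every SL₄-map between words over 𝔽_p lifts to 𝒪. Therefore all such maps preserve the subspaces J̄_S.

For n ≥ 1, identify End_{𝔽_p}(E^{⊗n}) with the word X_n = E^{⊗n} ⊗ (E*)^{⊗n}. Let I_S(n) be the preimage of J̄_S(X_n) in 𝔽_pS_n. Left and right multiplication by permutations are SL₄-maps, so I_S(n) is a two-sided ideal.

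The map X_n → X_{n+1}, a ↦ a⊗id, is equivariant. It has an equivariant left inverse: compose with the transposition (n, n+1) and take the trace over the last factor. Hence

$$I_S(n+1)\cap\mathbb F_pS_n=I_S(n).$$

So I_S = ⋃_n I_S(n) is an ideal of 𝔽_pS_∞ that meets 𝔽_pS_n in I_S(n).

Let S ⊂ S′ and m ∈ S′∖S, and put n = 4d_m. Over K, the module T_m is a summand of E^{⊗n}, and **1** is a summand of (E*)^{⊗4}. Thus T_m is a summand of X_n.

By (1), J_S(X_n) ≠ J_{S′}(X_n). Comparing dimensions gives J̄_S(X_n) ≠ J̄_{S′}(X_n). Finally, 𝔽_pS_n surjects onto M_{𝔽_p}(X_n) by characteristic-free Schur–Weyl duality [DP]. Hence I_S(n) ≠ I_{S′}(n). ∎

## 5. Proof of Theorem B

Since 𝔰𝔩₄ = 𝔰𝔬₆, the module W is the quantum vector representation of 𝔰𝔬₆. Framed unoriented tangles therefore act on tensor powers of W, over ℤ[q^{±1}]; see [W]. The crossing Ř, the cup and the cap satisfy the Kauffman relations

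$$\check R-\check R^{-1}=(q-q^{-1})(1-\mathrm{cup}\circ\mathrm{cap}),\qquad \check R\circ\mathrm{cup}=q^{-5}\,\mathrm{cup}.\tag{2}$$

An unlinked circle is a scalar. At q = 1 the crossing is the flip, and the cup and cap come from the invariant symmetric form.

Let θ be the involution of W that exchanges the standard basis vectors e₁∧e₄ and e₂∧e₃ and fixes the other four. It intertwines the action with its twist by the diagram automorphism. Acting diagonally on tensor powers, θ preserves invariants and commutes with tangles. At q = 1 over ℚ, it is an element of O₆ of determinant −1.

Let D_R(N) ⊂ M_R(W^{⊗N})^θ be the R-span of the tangles from 0 points to N points.

**Lemma 5.1.** *For all but finitely many roots of unity ζ, we have D_K(N) = M_K(W^{⊗N})^θ for every N.*

*Proof.* First fix N and let R = ℚ[q^{±1}]. By (F1), M_R(W^{⊗N}) commutes with specialization, and so does its θ-fixed summand. At q = 1 that summand becomes the space of O₆-invariants. Matchings span this space, by the first fundamental theorem.

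Thus M_R(W^{⊗N})^θ/D_R(N) is a finitely generated torsion R-module. After excluding finitely many ζ, the lemma holds for all N ≤ 24, and ℓ ≥ 7. We show that it then holds for all N. We may assume N is even, since otherwise there are no invariants.

As ℓ ≥ 7, the modules E^{⊗2}, E^{⊗4} and W^{⊗3} are semisimple and decompose as in the classical case. So W is a summand of Y = E⊗E = W ⊕ Δ(2ω₁), and Y is a summand of W^{⊗3}. There is also a split injection δ: **1** → Y^{⊗2}.

Let x ∈ M_K(W^{⊗N}). It is the projection of an invariant in Y^{⊗N} = E^{⊗2N}. Because δ^{⊗N/2} is split, (F2) shows that this invariant is h·δ^{⊗N/2} for some h ∈ H_{2N}. Each Hecke generator acts on at most two adjacent factors Y.

Now realize each Y as a retract of W^{⊗3}. This writes x as a linear combination of composites of maps id⊗g⊗id, where g: W^{⊗a} → W^{⊗b} is a homomorphism and a, b ≤ 6.

By duality, such a g corresponds to an invariant y ∈ W^{⊗(a+b)}. By naturality of the braiding, id⊗g⊗id is the operation of tensoring with y and then applying a tangle. Consequently x is a linear combination of vectors

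$$\tau(y_1\otimes\cdots\otimes y_s),$$

where τ is a tangle and each y_i is an invariant with at most 12 tensor factors. We may take each y_i to be a θ-eigenvector.

Suppose θx = x. Applying (1+θ)/2 leaves only the terms with an even number of y_i of eigenvalue −1. Reorder the y_i by braidings and group those factors in pairs. Each pair, and each remaining factor, is a θ-fixed invariant with at most 24 tensor factors. All of these are combinations of tangles, so x ∈ D_K(N). ∎

Choose ζ of p-power order satisfying Lemma 5.1.

By (2), changing a crossing or the framing of a tangle changes its value by an element of πD_𝒪(N). Hence, modulo πD_𝒪(N), closed components contribute only scalars, and the class of a tangle without closed components depends only on its matching. We obtain surjections

$$\Psi_N:A_N^+\longrightarrow D_{\mathcal O}(N)/\pi D_{\mathcal O}(N).$$

Under these maps, adjacent transpositions correspond to crossings. Multiplication by the generator of A⁺ corresponds to tensoring with the cup.

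The lattices J_S(W^{⊗N}) ∩ D_𝒪(N) are stable under both operations. So the preimages under Ψ_N of their reductions form an ideal I_S⁺ of A⁺. Each lattice is saturated in D_𝒪(N). By Lemma 5.1, its reduction has dimension

$$\dim_K\big(J_S(W^{\otimes N})\cap M_K(W^{\otimes N})^\theta\big).\tag{3}$$

Let S ⊂ S′ and m ∈ S′∖S. The module T_m is a summand of Δ(2ω₁)^{⊗2d_m}, hence of W^{⊗N} for N = 6d_m. Choose an inclusion ι with retraction r, and put x = ιf_m.

The vector θx lies in Hom(T_{−m},W^{⊗N})∘f_{−m}. So x+θx is a θ-fixed element of J_{S′}(W^{⊗N}). Proposition 3.1 gives r(x+θx) = f_m ≠ 0. By (1), x+θx ∉ J_S(W^{⊗N}). Thus (3) is strictly larger for S′ than for S, and the family (I_S⁺) is strict.

Finally, write y_{ab} = −y_{ba} for the generator of A⁻. Send the matching {a₁,b₁},…,{a_s,b_s} to

$$\operatorname{sgn}(a_1b_1\cdots a_sb_s)\,y_{a_1b_1}\cdots y_{a_sb_s}.$$

This identifies A⁺_{2s} ⊗ sgn with A⁻_{2s}, compatibly with multiplication. So A⁺ and A⁻ have isomorphic lattices of ideals. ∎

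## 6. Proof of Theorem A

### 6.1. Degree two

**Lemma 6.1.** *Sym(F) has a strict family of GL-ideals when F is Sym²V, Λ²V or V^{(a)} ⊗ V^{(b)}.*

*Proof.* Let I be an ideal of A^±. We claim that the GL-ideal it generates has multilinear part exactly I. The part of the Schur algebra from weight (1ⁿ) to itself is kS_n. So the subfunctor generated by I_n has multilinear part I_n. Also, a product of weight vectors has multilinear weight only if the factors are multilinear with disjoint supports. This proves the claim, and Theorem B gives the first two cases.

For two independent spaces V and V′, the weight space (1ⁿ;1ⁿ) of Sym(V⊗V′) is the bimodule kS_n. By the same argument, the ideals I_S(n) of §4 generate a strict family of GL×GL-ideals. Substituting V^{(a)} and V^{(b)} for the two spaces gives the last case. ∎

### 6.2. Restricted simple functors

**Proposition 6.2.** *Let L be a simple functor of degree d ≥ 2 with p-restricted highest weight. Then Sym(L) has a strict family of GL-ideals.*

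*Proof.* Put r = d−2.

**Step 1: a map from bilinear forms.** The multilinear weight space of L is nonzero [Gr, §6.4]. Equivalently, Hom(L,V^{⊗d}) ≠ 0. An eigenvector of the transposition (1 2) in this space gives an embedding

$$L\hookrightarrow Q\otimes V^{\otimes r}.$$

For odd p, the functor Q is Sym²V or Λ²V. For p = 2 we first get Q = Γ²V. The composite L → V^{(1)}⊗V^{⊗r} vanishes, because its target has no multilinear weight. So for p = 2 we take Q = Λ²V, the kernel of Γ²V → V^{(1)}.

A *form* will mean a symmetric form (ε = 1) if Q = Sym²V, and an alternating form (ε = −1) if Q = Λ²V.

Now let V be a finite-dimensional space and X = Spec Sym(L(V)). The embedding assigns to a form β on V and a linear map u: V → k^r a point φ(β,u) of X, naturally in V.

A nonzero multilinear element of L gives a natural map V^{⊗d} → L(V). So each point x of X, over any k-algebra, defines a d-linear function ω_x on V. For x = φ(β,u), it has the shape

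$$\omega_x(v_1,\dots,v_d)=\sum_{i<j}\beta(v_i,v_j)\,h_{ij}\big(uv_l:l\ne i,j\big).\tag{4}$$

Each h_{ij}(z₁,…,z_r) is a fixed linear combination of the monomials ∏_l z_{l,σ(l)}, σ ∈ S_r. After permuting the arguments, we may assume h := h₁₂ ≠ 0. Then:

(∗) For each nonzero z ∈ k^r, some value of h having z as an argument is nonzero.

To see this, choose σ with nonzero coefficient in h, and l such that coordinate σ(l) of z is nonzero. Put z in position l, and the basis vector e_{σ(l′)} in every other position l′. The same argument works over any extension of k.

**Step 2: the ideals.** Let (𝔞_S) be a strict family in Sym(Q), from Lemma 6.1. Fix a nondegenerate form β₀ on V₀ = k^{2r+2}.

Let Y = Spec C be the affine space of triples (β,u,t), with β and u as above and t: V → V₀ linear. Define

$$\Phi:Y\to X,\qquad \Phi(\beta,u,t)=\varphi(\beta+t^*\beta_0,\,u),\qquad \mathfrak b_S=(\Phi^*)^{-1}(\mathfrak a_SC).$$

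This construction is natural in V. So the 𝔟_S are GL-ideals of Sym(L), and they increase with S.

Let S ⊊ S′. Choose a space V′ and a homogeneous f ∈ 𝔞_{S′}(V′)∖𝔞_S(V′). Take V = k^r ⊕ V₀ ⊕ V′, with projections u₀ and t₀ onto the first two summands. Put

$$y_0=(0,u_0,t_0),\qquad x_0=\Phi(y_0),\qquad H_0=V_0\oplus V'.$$

We will find an element of 𝔟_{S′}(V)∖𝔟_S(V).

**Step 3: recovering ker u near x₀.** Let Gr be the Grassmannian of subspaces H ⊂ V of codimension r. Let Z ⊂ X×Gr be the closed subscheme on which ω_x vanishes whenever three of its arguments lie in H. We claim that the fibre of Z over x₀ is the single reduced point z₀ = (x₀,H₀).

The form t₀^*β₀ has rank 2r+2 on H₀. So it is nonzero on every subspace of H₀ of codimension at most r.

Let H be a geometric point of the fibre. Choose v₁, v₂ ∈ H∩H₀ on which this form takes the value 1. By (4),

$$\omega_{x_0}(v_1,v_2,v_3,\dots,v_d)=h(u_0v_3,\dots,u_0v_d).\tag{5}$$

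This vanishes if any of v₃,…,v_d lies in H. By (∗), u₀H = 0, so H = H₀.

A tangent vector to the fibre is the graph of ηψ, where ψ: H₀ → k^r is linear and η² = 0. Choose v₁, v₂ as before, now in ker ψ. Then (5) and (∗) give ψ = 0. This proves the claim.

The map Z → X is proper, so it is finite over a neighbourhood of x₀. By Nakayama's lemma, 𝒪_{X,x₀} → 𝒪_{Z,z₀} is surjective.

Put R = 𝒪_{Y,y₀}, and let B ⊂ R be the image of 𝒪_{X,x₀}. By (4), the pair (Φ, ker u) defines a map Spec R → Z. Hence B contains the pullback of every element of 𝒪_{Z,z₀}. Elements of B that are units in R are units in B.

**Step 4: a function in B.** Over R, the module H = ker u is the graph of a map H₀ → k^r. For a ∈ H₀, write ã for its lift to H, and let Ṽ₀ be the lift of V₀.

Choose w₁,…,w_r ∈ k^r ⊂ V with h(w₁,…,w_r) ≠ 0. By Step 3, B contains the values of the form

$$(a,a')\longmapsto\omega_\Phi(\tilde a,\tilde a',w_1,\dots,w_r)=c\cdot(\beta+t^*\beta_0)(\tilde a,\tilde a').$$

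Here c = h(uw₁,…,uw_r) is a unit of R.

The V₀-block of this form is invertible, as one sees at y₀. Its Schur complement is cΣ, where Σ is the Schur complement of (β+t^*β₀)|_H with respect to Ṽ₀. We regard Σ as an R-valued form on V′. The entries of cΣ lie in B. Therefore

$$g:=f(c\Sigma)=c^{\deg f}f(\Sigma)\in B.$$

**Step 5: g lies in 𝔞_{S′}R but not in 𝔞_SR.** Restrict to the subspace of Y where u = u₀, t = t₀ and β is pulled back from V′. There Σ is the generic form on V′, and 𝔞_S(V) maps into 𝔞_S(V′). As 𝔞_S(V′) is homogeneous, f stays outside it after localizing at the origin. Thus g ∉ 𝔞_SR.

For the other assertion, use the decomposition H = Ṽ₀ ⊕ (H∩ker t). Changing the complement of Ṽ₀ changes the Schur complement only by a change of basis. The forms β and β+t^*β₀ on H now have matrices

$$\begin{pmatrix}a&b\\ \varepsilon b^T&e\end{pmatrix},\qquad \begin{pmatrix}a_0+a&b\\ \varepsilon b^T&e\end{pmatrix}.$$

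Here a₀ is invertible and the entries of a lie in the maximal ideal. The Schur complement is e − εb^T(a₀+a)⁻¹b.

Over the completion R̂, there is a matrix P with

$$P^T+\varepsilon P+P^TaP=-\varepsilon(a_0+a)^{-1}.$$

Indeed, the right side and P^TaP are matrices of forms. The map P ↦ P^T+εP is onto the space of such matrices, since ε = 1 occurs only for odd p. Choose a linear right inverse κ. Then P ↦ κ(−ε(a₀+a)⁻¹ − P^TaP) is a contraction in the adic topology, and its fixed point solves the equation.

The restriction of β to the graph of Pb has matrix

$$e+b^T(P^T+\varepsilon P+P^TaP)b=e-\varepsilon b^T(a_0+a)^{-1}b.$$

So Σ is the pullback of β along an R̂-linear map V′⊗R̂ → V⊗R̂. Since 𝔞_{S′} is a strict polynomial subfunctor, f(Σ) ∈ 𝔞_{S′}R̂. By faithful flatness, g ∈ 𝔞_{S′}R.

**Step 6: clearing denominators.** Write g = Φ^*(g₁)/Φ^*(g₂), with g₁, g₂ ∈ Sym(L(V)) and g₂(x₀) ≠ 0. By Step 5, g₁ ∉ 𝔟_S.

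The ring C/𝔞_{S′}C is positively graded in the coordinates β, u−u₀ and t−t₀. It therefore injects into its localization at y₀. Hence Φ^*(g₁) ∈ 𝔞_{S′}C, that is, g₁ ∈ 𝔟_{S′}. ∎

### 6.3. All functors

Call F *bad* if Sym(F) has a strict family of GL-ideals. Badness has three permanence properties.

1. A Frobenius twist of a bad functor is bad. Precompose the ideals with V ↦ V^{(a)}.

2. If F is bad and homogeneous and F′ ≠ 0, then F⊗F′ is bad. The algebra Sym(F⊗F′) surjects onto ⊕_n Symⁿ(F)⊗Symⁿ(F′). A strict family (𝔞_S) in Sym(F) gives the strict family ⊕_n (𝔞_S)_n⊗Symⁿ(F′) in this quotient.

3. If a subquotient F′/F″ of F is bad, then F is bad. For each V, the ring Sym((F/F″)(V)) is a polynomial ring over Sym((F′/F″)(V)). So extension of ideals preserves strict inclusions. Now pull back to Sym(F).

By Steinberg's tensor product theorem, a simple functor is a product ⊗_i L_i^{(i)}, with each L_i simple of p-restricted highest weight. Suppose it is neither constant nor some V^{(a)}. Then either some L_i has degree at least two, or at least two of the L_i equal V.

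In the first case it is bad by Proposition 6.2 and properties 1 and 2. In the second case it is bad by Lemma 6.1 and property 2. By property 3, every F with such a composition factor is bad.

In the remaining case, all composition factors of F are constants or twists V^{(a)}. Functors split by degree, and simple modules for Schur algebras have no self-extensions. So F is a direct sum of these factors. Then Sym(F(k^∞)) is a polynomial ring over a noetherian ring, in finitely many rows of variables whose columns are permuted by S_∞. By Cohen's theorem [C, HS], even its S_∞-stable ideals satisfy ACC. This proves Theorem A. ∎
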